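\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{propconstr}[subsubsection]{Proposition-Construction}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\newtheorem{defn}[subsubsection]{Definition}
\newtheorem{fact}[subsubsection]{Fact}
\theoremstyle{remark}
\newtheorem{rem}[subsubsection]{Remark}
\newtheorem{exam}[subsubsection]{Example}
\newtheorem{notn}[subsubsection]{Notation}
\numberwithin{equation}{section}

\newcommand{\on}{\operatorname}
\newcommand{\ol}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\D}{\on{D}}
\newcommand{\Dh}{\on{D}_{\on{indhol}}}
\newcommand{\PsId}{\on{Ps-Id}}
\newcommand{\Eis}{\on{Eis}}
\newcommand{\CT}{\on{CT}}
\newcommand{\Bun}{\on{Bun}}
\newcommand{\Hom}{\on{Hom}}
\newcommand{\Sym}{\on{Sym}}
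\newcommand{\coFib}{\on{coFib}}
\newcommand{\pr}{\on{pr}}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\DL}{\mathbf{DL}}
\newcommand{\Id}{\mathbf{Id}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\bI}{\mathbf{I}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\BA}{\mathbb{A}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\bt}{\blacktriangle}
\newcommand{\git}{/\!\!/}

\begin{document}

\title[Deligne--Lusztig duality and good moduli spaces]{Deligne--Lusztig duality on stacks with good moduli spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Y$ be a smooth algebraic stack of finite type in characteristic $0$, with affine diagonal and a good moduli space $M$. We prove that $Y$ is miraculous in the sense of Drinfeld--Gaitsgory if and only if $M$ is separated. For quotients by reductive groups, we identify the inverse of the pseudo-identity functor with a Deligne--Lusztig complex indexed by the cones of a fan. In an appendix, we give a negative answer to the question of Drinfeld--Gaitsgory on compact generation for bundles with non-reductive structure group.
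\end{abstract}

\maketitle
\tableofcontents

\setcounter{section}{-1}
\section{Introduction}

\subsection{Motivation: miraculous stacks}

Let $Y$ be an algebraic stack of finite type with affine diagonal over an algebraically closed field $k$ of characteristic $0$. Continuous endofunctors of the DG-category $\D(Y)$ of D-modules are given by kernels on $Y\times Y$. The identity has kernel $\Delta_*(\omega_Y)$. The Verdier dual kernel $\Delta_!(k_Y)$ defines Drinfeld's \emph{pseudo-identity functor} $\PsId_Y$. Following \cite[\S 4.5]{DG15}, $Y$ is called \emph{miraculous} if $\PsId_Y$ is an equivalence.

On a smooth separated scheme, $\PsId_Y$ is a shift. The line with a doubled origin is not miraculous. As soon as $Y$ has stabilizers of positive dimension, its diagonal is not proper, and one faces the problem of deciding whether $Y$ is miraculous. The answer is known to be positive for:
\begin{itemize}
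\item the quotient of a vector space by the dilations (\cite{Ga16});
\item stacks with finitely many points (\cite{GY});
\item the adjoint quotient $G/\!\on{Ad}(G)$ of a reductive group (\cite{YD});
\item the stack $\Bun_G$ of $G$-bundles on a curve and its co-truncative quasi-compact open substacks (\cite{Ga17}).
\end{itemize}
Each proof uses special features of its example. To our knowledge the problem was open even for the quotient of a general linear representation of a reductive group. We solve it for all smooth stacks that have a good moduli space. We first describe the two closest works.

\subsubsection{Work of \cite{YD}}
Yom Din used the wonderful compactification of $G$ to filter the pseudo-identity functor of $G/\!\on{Ad}(G)$. The graded pieces are parabolic restrictions followed by inductions from the opposite parabolics. He also proved that this functor is invertible.

\subsubsection{Work of \cite{Ch}}
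Chen proved the Deligne--Lusztig duality on $\Bun_G$ conjectured by Drinfeld--Wang and Gaitsgory. His idea is to compactify the diagonal and to resolve the $*$-extension of the constant sheaf by a cube of $!$-extensions from the strata. This cube maps to the cube obtained by applying the (enhanced) functors $\Eis\circ\CT$ to $\Delta_!(k)$. To see that the map is invertible, he passes to the opposite parabolic, restricts to an open cell, and uses a contracting torus action.

\subsubsection{The current work}
We apply Chen's idea to a quotient $X/G$. The wonderful compactification is not suitable here, because the limits of points of $X$ under a cocharacter change as it moves inside a Weyl chamber. We therefore use a toroidal compactification of $G$ whose fan depends on $X$. The resulting compactified diagonal is smooth with normal crossing boundary, and it yields a left inverse of $\PsId$. Since $\PsId$ is self-dual, it is then invertible. The general case follows by \'etale descent on the good moduli space. A separate argument shows that $\PsId$ detects every failure of separatedness.

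\subsubsection{Relation with other work}
For $G=\Gm$, our compactification is made of two copies of Drinfeld's interpolation (see \cite{DG14}). Compactified diagonals of torus quotients were used by Koppensteiner \cite{Ko} to study Hochschild cohomology. Induction and restriction functors on smooth stacks with good moduli spaces are studied by Bu and Hennecart \cite{BH}, who prove a Mackey formula for them. We do not use that formula.

\subsection{Recollections: Eisenstein series on quotient stacks}\label{ssec-eis}

Let $G$ be a connected reductive group with a Borel subgroup $B$ and a maximal torus $T\subset B$. We call a $G$-variety $X$ \emph{admissible} if it is smooth and connected and has a $G$-invariant affine morphism to a separated scheme of finite type. Smooth connected affine $G$-varieties are admissible, and so are smooth connected GIT semistable loci. Fix an admissible $X$ and put $Y=X/G$.

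For a cocharacter $\lambda$ of $T$, let $X^0_\lambda$ be its fixed locus. Let $X^\pm_\lambda$ be the locus of $x$ such that $\lambda(t)^{\pm1}x$ has a limit as $t\to0$. These are smooth closed subschemes, the limit maps $q^\pm:X^\pm_\lambda\to X^0_\lambda$ are bundles of affine spaces, and $X^+_\lambda\cap X^-_\lambda=X^0_\lambda$. For the adjoint action on $G$, the same construction gives a Levi subgroup $L_\lambda$ and parabolics $P^\pm_\lambda$, with unipotent radicals $U^\pm_\lambda$.

For a rational cone $\sigma\subset X_*(T)_{\mathbb R}$, let $T_\sigma\subset T$ be the subtorus generated by the cocharacters in $\sigma$. Write $\sigma^\circ$ for the relative interior of $\sigma$.

\begin{defn}
A fan $\Sigma$ is \emph{adapted} to $X$ if it is smooth, its support is the dominant chamber, and $X^0_\lambda=X^{T_\sigma}$ for all $\sigma\in\Sigma$ and all cocharacters $\lambda\in\sigma^\circ$.
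\end{defn}

Adapted fans exist. Indeed, only finitely many subtori of $T$ occur as neutral components of stabilizers of points. Take a smooth subdivision of the chamber in which the cocharacter space of each of them cuts out a union of cones.

Fix an adapted $\Sigma$. We regard it as a category with an arrow $\sigma\to\tau$ whenever $\tau$ is a face of $\sigma$. The cone $0$ is final, and we put $\Sigma'=\Sigma-\{0\}$. The next lemma is proved in \S\ref{ssec-linear}.

\begin{lem}\label{lem-attractors}
The loci $X^\pm_\lambda$ do not depend on $\lambda\in\sigma^\circ$. Denote them by $X^\pm_\sigma$. For $\sigma\to\tau$, the locus $X^+_\sigma$ is the preimage of $X^0_\tau\cap X^+_\sigma$ under $X^+_\tau\to X^0_\tau$.
\end{lem}

Put $Y^0_\sigma=X^0_\sigma/L_\sigma$ and $Y^\pm_\sigma=X^\pm_\sigma/P^\pm_\sigma$, and consider
\[ Y\xleftarrow{\ \fp^\pm_\sigma\ }Y^\pm_\sigma\xrightarrow{\ \fq^\pm_\sigma\ }Y^0_\sigma. \]
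The map $\fp^+_\sigma$ is schematic and proper. The map $\fq^+_\sigma$ is smooth, and over $X^0_\sigma$ it is a bundle of affine spaces divided by a unipotent group. Hence $\fq^{+,*}_\sigma$ is defined on all D-modules and is fully faithful. We obtain an adjoint pair of continuous functors
\[ \Eis_\sigma:=\fp^+_{\sigma,*}\circ\fq^{+,*}_\sigma,\qquad \CT_\sigma:=\fq^+_{\sigma,*}\circ\fp^{+,!}_\sigma. \]

Let $\bI(\sigma)\subset\D(Y^+_\sigma)$ be the essential image of $\fq_\sigma^{+,*}$. We identify it with $\D(Y^0_\sigma)$. For $\sigma\to\tau$, Lemma \ref{lem-attractors} gives
\[ Y^+_\sigma\simeq Y^+_\tau\times_{Y^0_\tau}\big((X^0_\tau\cap X^+_\sigma)/(L_\tau\cap P^+_\sigma)\big), \]
and $\fq^+_\sigma$ factors through the second projection. By base change, pushforward along the proper map $Y^+_\sigma\to Y^+_\tau$ sends $\bI(\sigma)$ into $\bI(\tau)$. Thus $\sigma\mapsto\bI(\sigma)$ is a diagram of DG-categories whose arrows have continuous right adjoints. The counits of these adjunctions define a functor
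\[ \DL:\Sigma\to\on{End}(\D(Y)),\qquad\sigma\mapsto\Eis_\sigma\circ\CT_\sigma, \]
with $\DL(0)=\Id$. Formally, $\DL(-)(\cF)$ is obtained from the presentable fibration classifying $\bI$: take the Cartesian section with value $\cF$ at $0$, and push it to the fiber over $0$ along coCartesian arrows.

\subsection{The main theorems}

A \emph{good moduli space} (\cite{Al}) is a quasi-compact, quasi-separated map $\pi:Y\to M$ to an algebraic space such that $\pi_*$ is exact on quasi-coherent sheaves and $\pi_*\mathcal O_Y=\mathcal O_M$.

\begin{thm}\label{thm-main}
Let $Y$ be a smooth algebraic stack of finite type over $k$ with affine diagonal, and let $\pi:Y\to M$ be a good moduli space. Then $Y$ is miraculous if and only if $M$ is separated.
\end{thm}

\begin{exam}
The following stacks are therefore miraculous.
\begin{itemize}
\item All quotients of smooth affine varieties by reductive groups. These include $V/G$ for any representation $V$, the representations of any quiver with fixed dimension vector, and $H_1\backslash G/H_2$ for reductive $H_1,H_2\subset G$.
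\item All smooth GIT quotient stacks $X^{\on{ss}}/G$.
\item The connected components of the stack of semistable $G$-bundles on a curve of any genus.
\item All smooth, $\Theta$-reductive, $S$-complete stacks of finite type with affine diagonal. By \cite[Theorem A]{AHH}, these two valuative conditions characterize the existence of a separated good moduli space.
\end{itemize}
\end{exam}

\subsubsection{A formula for the inverse}
For quotient stacks we prove more.

\begin{thm}\label{thm-DL}
Let $X$ be an admissible $G$-variety, $\Sigma$ an adapted fan, and $Y=X/G$. Then $Y$ is miraculous, and
\begin{equation}\label{eqn-DL}
\coFib\big(\colim_{\sigma\in\Sigma'}\DL(\sigma)\to\Id\big)\simeq\PsId_Y^{-1}[-2\dim Y].
\end{equation}
\end{thm}

In particular, the left-hand side depends neither on $\Sigma$ nor on the presentation of $Y$.

\begin{exam}
For $G=\Gm$ the fan has two rays, and the left-hand side of (\ref{eqn-DL}) is the cofiber of $\Eis_+\CT_+\oplus\Eis_-\CT_-\to\Id$. If $G$ is adjoint and acts on $X=G$ by conjugation, the faces of the chamber form an adapted fan. We then get the complex indexed by standard parabolics, with differentials given by counits. A description of the differentials in this last case was anticipated in the introduction of \cite{Ch}.
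\end{exam}

The following consequence says that $\pi$ behaves like a proper map up to Deligne--Lusztig duality.

\begin{cor}\label{cor-proper}
In Theorem \ref{thm-main}, assume that $Y$ is connected and $M$ is separated. Then $\pi^!$ has a left adjoint defined on all of $\D(Y)$, namely
\[ \pi_!\simeq\pi_\bt\circ\PsId_Y^{-1}[-2\dim Y], \]
where $\pi_\bt$ is the renormalized pushforward.
\end{cor}

\begin{rem}\label{rem-questions}
Theorem \ref{thm-main} does not treat singular stacks or stacks without a good moduli space. In particular it does not contain the results of \cite{Ga17} and \cite{GY}.

One may ask whether $\Bun_H$ is miraculous for non-reductive $H$. A preliminary question, posed in the introduction of \cite{DG15}, is whether $\D(\Bun_H)$ is compactly generated for every connected affine group $H$. The same question is posed there for $\Bun_P$ and its compactifications $\ol\Bun_P$ and $\wt\Bun_P$, where $P$ is a general parabolic. Theorem \ref{thm-counter} answers these questions negatively. Its proof is independent of the main theorems, but the obstruction is again non-separatedness. We do not treat $\ol\Bun_B$, for which \cite{DG15} expects a positive answer.
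\end{rem}

\subsection{Organization of this paper}
In \S\ref{sec-outline} we deduce the main theorems from statements grouped into four steps. These are proved in \S\S\ref{sec-1}--\ref{sec-4}. Appendix \ref{app} concerns non-reductive structure groups.

\subsection{Notations and conventions}

\begin{notn}[Stacks]
Outside Appendix \ref{app}, stacks are of finite type over $k$ and have affine diagonal. Algebraic spaces are quasi-separated. Since D-modules do not see nilpotents, we identify fiber products only up to reduction.
\end{notn}

\begin{notn}[Kernels]
By \cite{DG13}, $\D(Y)$ is compactly generated and self-dual, and $\D(Y_1\times Y_2)\simeq\D(Y_1)\otimes\D(Y_2)$. The functor with kernel $\cK$ is $\pr_{1,\bt}(\cK\otimes^!\pr_2^!(-))$. For a continuous endofunctor $\Phi$ of $\D(Y)$, the kernel of $\Phi\circ\PsId_Y$ is
\[ \bE(\Phi):=(\Phi\otimes\Id)(\Delta_!(k_Y)). \]
\end{notn}

\begin{notn}[D-modules]
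Let $\Dh\subset\D$ denote the ind-holonomic objects. On them $f_!$ and $f^*$ are defined and satisfy base change. The functors $f_\bt$ and $f^!$ satisfy base change on all D-modules. For both statements, with their higher coherences, see \cite[Appendix A]{Ch}. The \emph{length} of a bounded holonomic complex is the sum of the lengths of its cohomologies.
\end{notn}

\section{Outline of the proof}\label{sec-outline}

In Steps 1--3, $X$, $\Sigma$ and $Y$ are as in Theorem \ref{thm-DL}.

\subsection{Step 1: compactifying the diagonal}

Write $a\mapsto\bar a$ for the projections $P^\pm_\sigma\to L_\sigma$, and put
\[ S_\sigma:=\{(a,b)\in P^+_\sigma\times P^-_\sigma:\ \bar b\bar a^{-1}\in T_\sigma\}. \]

\begin{propconstr}\label{pc-comp}
The diagonal factors as
\[ Y\xrightarrow{\ j\ }\ol Y\xrightarrow{\ \ol\Delta\ }Y\times Y, \]
where $\ol Y$ is smooth, $\ol\Delta$ is schematic and proper, and $j$ is the complement of normal crossing divisors $D_\rho$ indexed by the rays of $\Sigma$. Moreover:
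\begin{itemize}
\item[(1)] A set of these divisors has empty intersection unless its rays span a cone $\sigma\in\Sigma$. The locus lying on exactly the $D_\rho$ with $\rho\subset\sigma$ is
\[ \ol Y_\sigma\simeq(X^+_\sigma\times_{X^0_\sigma}X^-_\sigma)/S_\sigma. \]
\item[(2)] On $\ol Y_{\le\sigma}:=\bigcap_{\rho\subset\sigma}D_\rho$, the map $\ol\Delta$ lifts to a proper schematic map $\ol\Delta_\sigma:\ol Y_{\le\sigma}\to Y^+_\sigma\times Y$, functorially in $\sigma$. On $\ol Y_\sigma$ it is given by the two projections.
\end{itemize}
\end{propconstr}

\subsection{Step 2: comparing two diagrams}

We use the following gluing lemma of Chen.

\begin{lem}[{\cite[Appendix C]{Ch}}]\label{lem-cube}
Let $W$ be a stack with closed substacks $D_\rho$ indexed by a finite set $R$. For $J\subset R$, let $i_J:W_J\to W$ be the locus lying on exactly the $D_\rho$ with $\rho\in J$. Consider cubes $J\mapsto K(J)$ in $\Dh(W)$, contravariant in $J$, such that $K(J)$ is $!$-extended from $W_J$. The functor
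\[ K\mapsto\coFib\big(\colim_{J\ne\emptyset}K(J)\to K(\emptyset)\big) \]
is an equivalence from such cubes to $\Dh(W)$. The cube attached to $\cF$ has vertices $i_{J,!}i_J^*(\cF)[-|J|]$.
\end{lem}

This equivalence commutes with $*$-pullbacks, and hence so does its inverse.

Apply the lemma to $j_*(k_Y)$ on $\ol Y$. The resulting cube vanishes at the sets that do not span a cone, so it is the left Kan extension of its restriction
\[ \bK:\Sigma\to\Dh(\ol Y),\qquad\sigma\mapsto i_{\sigma,!}\,i_\sigma^*\,j_*(k_Y)[-\dim\sigma]. \]
Therefore
\begin{equation}\label{eqn-resolution}
\coFib\big(\colim_{\sigma\in\Sigma'}\bK(\sigma)\to\bK(0)\big)\simeq j_*(k_Y),\qquad\bK(0)\simeq j_!(k_Y).
\end{equation}
We regard $\bK(\sigma)$ also as an object on $\ol Y_{\le\sigma}$.

\begin{prop}\label{prop-constant}
We have $\ol\Delta_{\sigma,!}\bK(\sigma)\simeq(\fq^+_\sigma\times\on{id})^*(\cF_\sigma)$ for an object $\cF_\sigma\in\Dh(Y^0_\sigma\times Y)$.
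\end{prop}

Note that $\cF_0=\Delta_!(k_Y)$. From now on, $\Eis_\sigma$ and $\CT_\sigma$ also denote the functors acting in the first variable of a product with $Y$. The arrow $\bK(\sigma)\to\bK(0)$ gives a pair of adjoint morphisms
\[ \vartheta_\sigma:\Eis_\sigma(\cF_\sigma)\to\cF_0,\qquad\theta_\sigma:\cF_\sigma\to\CT_\sigma(\cF_0). \]

\begin{propconstr}\label{pc-nt}
There is a natural transformation $\ol\Delta_!\circ\bK\to\bE\circ\DL$ of functors on $\Sigma$ whose value at $\sigma$ is $\Eis_\sigma(\theta_\sigma)$.
\end{propconstr}

\subsection{Step 3: calculating on the open cell}

On ind-holonomic objects, put $\CT^-_{\sigma,!}:=\fq^-_{\sigma,!}\circ\fp_\sigma^{-,*}$, again acting in the first variable.

\begin{prop}\label{prop-split}
There is a morphism $\beta:\CT_\sigma(\cF_0)\to\CT^-_{\sigma,!}(\cF_0)$ such that $\beta\circ\theta_\sigma$ is invertible.
\end{prop}

\begin{lem}\label{lem-length}
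The pullbacks of $\CT_\sigma(\cF_0)$ and $\CT^-_{\sigma,!}(\cF_0)$ to $X^0_\sigma\times X$ are bounded holonomic complexes of the same length.
\end{lem}

\subsubsection{Deduction of Theorem \ref{thm-DL}}
By Proposition \ref{prop-split}, $\theta_\sigma$ is the inclusion of a direct summand isomorphic to $\CT^-_{\sigma,!}(\cF_0)$. By Lemma \ref{lem-length}, the complementary summand is zero. Hence $\theta_\sigma$ is invertible, and $\ol\Delta_!\circ\bK\simeq\bE\circ\DL$.

Let $\Phi$ be the left-hand side of (\ref{eqn-DL}). By (\ref{eqn-resolution}) and the properness of $\ol\Delta$,
\[ \bE(\Phi)\simeq\ol\Delta_!\,j_*(k_Y)\simeq\Delta_*(k_Y)\simeq\Delta_*(\omega_Y)[-2\dim Y]. \]
This means that $\Phi\circ\PsId_Y\simeq\Id[-2\dim Y]$. The kernel $\Delta_!(k_Y)$ is symmetric, so $\PsId_Y$ is its own dual. Passing to dual functors gives $\PsId_Y\circ\Phi^\vee\simeq\Id[-2\dim Y]$. Thus $\PsId_Y$ has a left and a right inverse.

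\qed[Theorem \ref{thm-DL}]

\subsection{Step 4: localizing on the good moduli space}

Now let $\pi:Y\to M$ be as in Theorem \ref{thm-main}. Factor the diagonal as
\[ Y\xrightarrow{\ \delta\ }Y\times_MY\xrightarrow{\ f\ }Y\times Y \]
and put $\cK=\delta_!(k_Y)$. The map $f$ is a base change of the diagonal of $M$, so it is a schematic monomorphism. Let $\PsId_{Y/M}$ be the functor with kernel $f_*(\cK)$. The morphism $f_!(\cK)\to f_*(\cK)$ defines
\[ \alpha:\PsId_Y\to\PsId_{Y/M}. \]

\begin{prop}\label{prop-relative}
The functor $\PsId_{Y/M}$ is an equivalence.
\end{prop}

\begin{prop}\label{prop-alpha}
If $Y$ is miraculous, then $\alpha$ is invertible. If $\alpha$ is invertible, then $M$ is separated.
\end{prop}

If $M$ is separated, then $f$ is a closed embedding and $\alpha$ is invertible. So $Y$ is miraculous by Proposition \ref{prop-relative}. The converse is Proposition \ref{prop-alpha}.

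\qed[Theorem \ref{thm-main}]

\section{Step 1}\label{sec-1}

We first study the action of $T_\sigma$ by reducing to a vector space. We then spread the result over a toroidal compactification of $G$.

\subsection{The linear model}\label{ssec-linear}

Fix $\sigma\in\Sigma$. The primitive generators of its rays identify $T_\sigma$ with $\Gm^r$. Let $A_\sigma=\BA^r\supset T_\sigma$, and let $\wt X_\sigma$ be the closure of $\{(t,x,tx)\}$ in $A_\sigma\times X\times X$.

The invariant affine morphism from $X$ has separated target. It therefore takes equal values at the two $X$-coordinates of a point of $\wt X_\sigma$, and at a point and its limit. So in this subsection we may assume that $X$ is affine. All our constructions are then compatible with \'etale base change on $X\git T_\sigma$.

Let $x_0\in X^{T_\sigma}$ and $W=T_{x_0}X$. Luna's slice theorem \cite{Lu} gives an open neighborhood $S$ of the image of $x_0$ in $X\git T_\sigma$, an \'etale map $S\to W\git T_\sigma$, and an equivariant isomorphism
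\begin{equation}\label{eqn-luna}
X|_S\simeq S\times_{W\git T_\sigma}W.
\end{equation}
Since $\Sigma$ is adapted, no nonzero weight of $W$ vanishes at a rational point of $\sigma^\circ$. Hence $W=W_+\oplus W_0\oplus W_-$, where the weights are respectively positive on $\sigma^\circ$, zero, and negative on $\sigma^\circ$. In particular, the operators $t|_{W_+}$ and $t^{-1}|_{W_-}$ extend regularly to $t\in A_\sigma$.

\subsubsection{Proof of Lemma \ref{lem-attractors}}
Any point of a locus in the statement has a $T_\sigma$-fixed point in the closure of its $T_\sigma$-orbit. By (\ref{eqn-luna}), we may therefore replace $X$ by $W$. Then $W^\pm_\lambda=W_\pm\oplus W_0$ for all $\lambda\in\sigma^\circ$.

Let $\mu\in\tau^\circ$. Its weights are nonnegative on $W_+$ and nonpositive on $W_-$. A vector $w$ has a $\mu$-limit if and only if the components of $w_-$ of negative $\mu$-weight vanish. This limit lies in $W_+\oplus W_0$ if and only if the other components of $w_-$ vanish as well.

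\qed[Lemma \ref{lem-attractors}]

\begin{lem}\label{lem-interp}
\mbox{}
\begin{itemize}
\item[(1)] The map $\wt X_\sigma\to A_\sigma$ is smooth along its fiber over $0$, and this fiber is $X^+_\sigma\times_{X^0_\sigma}X^-_\sigma$.
\item[(2)] The map $(t,x,y)\mapsto(t,y)$ identifies $\{(t,x,y)\in\wt X_\sigma:x\in X^-_\sigma\}$ with $A_\sigma\times X^-_\sigma$. On this locus, $q^-(x)=q^-(y)$.
\end{itemize}
\end{lem}

\proof
A point $(0,x,y)\in\wt X_\sigma$ is the specialization of some $(t,x',tx')$ with $t\in T_\sigma(k(\!(z)\!))$ and $x',tx'\in X(k[\![z]\!])$. The valuation $\lambda$ of $t$ lies in $\sigma^\circ$. Let $\phi$ be a function with $\phi(s\,\cdot)=\chi(s)\phi$ for $s\in T_\sigma$, where $\langle\chi,\lambda\rangle<0$. Since $\chi(t)\phi(x')$ is integral, $\phi(x)=0$. Hence $x\in X^+_\lambda$.

It follows that all points in (1) and (2) lie over the image of $X^{T_\sigma}$ in $X\git T_\sigma$. By (\ref{eqn-luna}) we may replace $X$ by $W$. Now $\wt W_\sigma$ is the image of the closed embedding
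\[ A_\sigma\times W\to A_\sigma\times W\times W,\qquad(t,w)\mapsto(t,\ w_++w_0+t^{-1}w_-,\ tw_++w_0+w_-). \]
Both claims can be read off from this formula. The locus in (2) is $w_+=0$.

\qed[Lemma \ref{lem-interp}]

\subsection{Proof of Proposition-Construction \ref{pc-comp}}

Let $(a,b)\in G\times G$ act on $G$ by $g\mapsto bga^{-1}$. Let $U^\pm$ be the unipotent radicals of $B$ and of its opposite.

\begin{fact}[{see \cite[\S\S6.1--6.2]{BK}}]\label{fact-toroidal}
The fan $\Sigma$ defines a smooth complete $(G\times G)$-equivariant compactification $\ol G$ of $G$ with the following properties.
\begin{itemize}
\item[(1)] The boundary has normal crossings, and its components are indexed by the rays. The strata are the orbits $O_\sigma$, $\sigma\in\Sigma$. The orbit $O_\sigma$ contains $e_\sigma=\lim_{t\to0}\lambda(t)$ for $\lambda\in\sigma^\circ$, and the stabilizer of $e_\sigma$ is $S_\sigma$.
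\item[(2)] The inclusion of $T_\sigma$ extends to $A_\sigma\to\ol G$, with $0\mapsto e_\sigma$. If $T=T'\times T_\sigma$, then multiplication $U^+\times T'\times A_\sigma\times U^-\to\ol G$ is an open embedding.
\item[(3)] The map $O_\sigma\to G/P^+_\sigma$, $(a,b)e_\sigma\mapsto aP^+_\sigma$, extends to the closure $\ol O_\sigma$.
\end{itemize}
\end{fact}

Property (3) is inherited from the wonderful compactification of the adjoint group, to which $\ol G$ maps.

Let $\wt X\subset\ol G\times X\times X$ be the closure of $\{(g,x,gx)\}$. It is stable under $(a,b)(g,x,y)=(bga^{-1},ax,by)$. We define
\[ \ol Y:=\wt X/(G\times G). \]
The part over $G$ is $Y$. The map to $Y\times Y$ is schematic and proper because $\ol G$ is complete.

By equivariance, the restriction of $\wt X$ to the chart in Fact \ref{fact-toroidal}(2) is $U^+\times T'\times\wt X_\sigma\times U^-$. By Lemma \ref{lem-interp}(1), $\wt X\to\ol G$ is smooth along the fiber over each $e_\sigma$. Hence \emph{$\wt X\to\ol G$ is smooth}. Let the $D_\rho$ be the pullbacks of the boundary divisors. Claim (1) now follows from Fact \ref{fact-toroidal}(1) and Lemma \ref{lem-interp}(1).

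For (2), consider the map $\wt X|_{\ol O_\sigma}\to G/P^+_\sigma\times X\times X$. If $\sigma'\to\sigma$, then $e_{\sigma'}$ lies in the closure of $Te_\sigma$, so it maps to the base point of $G/P^+_\sigma$. Also $X^+_{\sigma'}\subset X^+_\sigma$. Since its source is reduced, our map factors through the closed subscheme $(G\times^{P^+_\sigma}X^+_\sigma)\times X$. These are proper equivariant maps of varieties. They are compatible as $\sigma$ varies, as one checks over the points $e_{\sigma'}$. Dividing by $G\times G$ gives the maps $\ol\Delta_\sigma$.

\qed[Proposition-Construction \ref{pc-comp}]

\section{Step 2}\label{sec-2}

The first result of this step is a base change. The second is the formal argument of \cite[\S2.3]{Ch}, with $Y^+_\sigma$ in place of the prestack of generic reductions.

\subsection{Proof of Proposition \ref{prop-constant}}

Put $S'_\sigma=S_\sigma/(U^+_\sigma\times1)\subset L_\sigma\times P^-_\sigma$ and $Z=X^-_\sigma/S'_\sigma$. The map $X^-_\sigma\to X^0_\sigma\times X$ induces $Z\to Y^0_\sigma\times Y$. By Proposition-Construction \ref{pc-comp},
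\[ \ol Y_\sigma\simeq(Y^+_\sigma\times Y)\times_{Y^0_\sigma\times Y}Z. \]
Since $\ol Y\to\ol G/(G\times G)$ is smooth, $i_\sigma^*j_*(k_Y)$ is the $*$-pullback of a holonomic complex on $\BB S_\sigma$. As $U^+_\sigma$ is unipotent, this complex is pulled back from $\BB S'_\sigma$. Hence $i_\sigma^*j_*(k_Y)$ is pulled back from $Z$. The claim follows by base change in the above fiber product.

\qed[Proposition \ref{prop-constant}]

\subsection{Proof of Proposition-Construction \ref{pc-nt}}

Let $\ol{\mathcal D}$, $\mathcal D^+$ and $\mathcal I$ be the presentable fibrations over $\Sigma$ classifying
\[ \sigma\mapsto\D(\ol Y_{\le\sigma}),\qquad\sigma\mapsto\D(Y^+_\sigma\times Y),\qquad\sigma\mapsto\bI(\sigma)\otimes\D(Y), \]
where the transition functors are proper pushforwards. The maps $\ol\Delta_\sigma$ give a functor $\ol{\mathcal D}\to\mathcal D^+$, and $\mathcal I$ is a full subcategory of $\mathcal D^+$. Both functors preserve coCartesian arrows.

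Pushforward along a closed embedding is fully faithful, so $\ol{\mathcal D}$ is a full subcategory of $\D(\ol Y)\times\Sigma$. Therefore $\bK$ defines a section of $\ol{\mathcal D}$. By Proposition \ref{prop-constant}, its image in $\mathcal D^+$ is a section $\sigma\mapsto\cF_\sigma$ of $\mathcal I$.

Since $0$ is final, any section of $\mathcal I$ maps canonically to the Cartesian section with the same value at $0$. In our case this map is $\theta_\sigma$ at $\sigma$. Now push both sections to the fiber over $0$ along coCartesian arrows. The first becomes $\ol\Delta_!\circ\bK$. The second becomes $\bE\circ\DL$, by the definition of $\DL$.

\qed[Proposition-Construction \ref{pc-nt}]

\section{Step 3}\label{sec-3}

We fix $\sigma$ and omit it from $X^\pm$, $X^0$, $Y^\pm$, $Y^0$, $P^\pm$ and $L$. The point of this step is that $Y^-\times_Y\ol Y$ has an open substack which is a product with $A_\sigma/T_\sigma$. It reduces Proposition \ref{prop-split} to a calculation on the affine line.

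\subsection{Proof of Lemma \ref{lem-length}}

Let $\mathcal G$ be the pullback of $\cF_0$ to $X\times X$. It is bounded holonomic because $\Delta$ is schematic. It is equivariant for $\Gm$ acting on the first factor through some $\lambda\in\sigma^\circ$. Consider
\[ X\times X\xleftarrow{\ p^\pm\ }X^\pm\times X\xrightarrow{\ q^\pm\ }X^0\times X. \]
We have $X^0\times_{Y^0}Y^\pm=X^\pm/U^\pm_\sigma$, and $U^\pm_\sigma$ is unipotent. So, up to shifts, the two pullbacks in the lemma are $q^+_*p^{+,!}(\mathcal G)$ and $q^-_!p^{-,*}(\mathcal G)$. These are bounded holonomic. They are isomorphic by Braden's theorem (\cite{Br}; see \cite{DG14} for D-modules).

\qed[Lemma \ref{lem-length}]

\subsection{The open cell}

Form the fiber product along the first projection of $\ol Y$:
\[ N:=Y^-\times_Y\ol Y=\{(g,x,y)\in\wt X:x\in X^-\}/(P^-\times G). \]
Let $h:N\to Y^0\times Y$ be given by $\fq^-$ and the second projection.

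\begin{lem}\label{lem-cell}
The subset $\Omega=G\cdot A_\sigma\cdot P^-$ of $\ol G$ is open. Let $N^\circ\subset N$ be its preimage.
\begin{itemize}
\item[(1)] $\Omega$ contains $G$, and $\Omega\cap O_\sigma$ is the preimage of $P^-P^+/P^+\subset G/P^+$.
\item[(2)] $N^\circ\simeq(A_\sigma\times X^-)/(T_\sigma\times P^-)$, where $A_\sigma\times X^-$ is embedded in $\wt X$ by Lemma \ref{lem-interp}(2), and $(s,b)(t,y)=(ts^{-1},by)$.
\item[(3)] The restriction $h^\circ$ of $h$ factors through the projection $N^\circ\to X^-/(T_\sigma\times P^-)$.
\end{itemize}
\end{lem}

\proof
For $b\in P^-$, the element $c_t(b):=t^{-1}bt$ extends regularly to $t\in A_\sigma$. Put $\ol P=A_\sigma\times^{T_\sigma}P^-$, and let $P^-\times P^-$ act on it by
\[ (a,b)[t,p]=[t,\ c_t(b)\,p\,a^{-1}]. \]
The map $[t,p]\mapsto tp$ to $\ol G$ is equivariant, since it is so on the dense subset $P^-$. It induces a birational $(P^-\times G)$-equivariant map
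\[ \phi:G\times^{P^-}\ol P\to\ol G \]
with image $\Omega$.

We claim that $\phi$ is injective. The orbits in the source are represented by the points $[e_\tau,1]$, where $\tau$ runs over the faces of $\sigma$. They map to distinct orbits $O_\tau$. So it suffices to compare stabilizers. Let $(a,b)\in S_\tau$ with $a\in P^-$. Then $a\in P^+_\tau\cap P^-\subset L_\tau$, and therefore $b\in U^-_\tau T_\tau a\subset P^-$. The element $c_{e_\tau}(b)$ is the image of $b$ in $L_\tau$. Hence $c_{e_\tau}(b)a^{-1}\in T_\tau$, which says that $(a,b)$ fixes $[e_\tau,1]$. This proves the claim. By Zariski's main theorem, $\phi$ is an open embedding.

The set $\Omega\cap O_\sigma$ is the $(P^-\times G)$-orbit of $e_\sigma$. The group $1\times G$ is transitive on the fibers of $O_\sigma\to G/P^+$, because $S_\sigma\to P^+$ is surjective. This gives (1).

Using $\phi$, we get
\[ N^\circ\simeq\{(g,x,y)\in\wt X:\ g\in\ol P,\ x\in X^-\}/(P^-\times P^-). \]
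By the definition of $\ol P$, we may restrict to $g=t\in A_\sigma$. The remaining arrows with source $(t,x,y)$ are the pairs $(s\,c_t(b),b)$ with $(s,b)\in T_\sigma\times P^-$. Such a pair sends $(t,y)$ to $(ts^{-1},by)$. With Lemma \ref{lem-interp}(2), this gives (2).

Finally, $h^\circ$ sends $(t,y)$ to $(q^-(y),y)$, and it sends the above arrow to $(s\bar b,b)\in L\times G$. Neither depends on $t$. This gives (3).

\qed[Lemma \ref{lem-cell}]

\subsection{Proof of Proposition \ref{prop-split}}

The preimage of the open cell under $Y^-\times_YY^+\to P^-\backslash G/P^+$ is $(X^-\cap X^+)/L=Y^0$. By base change, $\CT^-_{\sigma,!}\circ\Eis_\sigma$ is the $*$-pullback to $Y^-\times_YY^+$ followed by the $!$-pushforward. Extension by zero from the open substack $Y^0$ therefore gives a natural transformation
\[ \mu:\Id\to\CT^-_{\sigma,!}\circ\Eis_\sigma \]
on $\Dh(Y^0\times Y)$. The object $\CT_\sigma(\cF_0)$ is holonomic by Lemma \ref{lem-length}. We define $\beta$ as the composition
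\[ \CT_\sigma(\cF_0)\xrightarrow{\ \mu\ }\CT^-_{\sigma,!}\Eis_\sigma\CT_\sigma(\cF_0)\xrightarrow{\on{counit}}\CT^-_{\sigma,!}(\cF_0). \]
By naturality of $\mu$,
\[ \beta\circ\theta_\sigma\simeq\CT^-_{\sigma,!}(\vartheta_\sigma)\circ\mu(\cF_\sigma). \]

We now compute the right-hand side on $N$. Below, all restrictions are $*$-pullbacks. By base change, $\CT^-_{\sigma,!}(\vartheta_\sigma)$ is the bottom arrow of the commutative square
\[
\begin{array}{ccc}
h^\circ_!(\bK(\sigma)|_{N^\circ})&\longrightarrow&h^\circ_!(\bK(0)|_{N^\circ})\\
\downarrow&&\downarrow\\
h_!(\bK(\sigma)|_N)&\longrightarrow&h_!(\bK(0)|_N).
\end{array}
\]
The object $\bK(\sigma)$ is $!$-extended from $\ol Y_\sigma$. By Lemma \ref{lem-cell}(1), the part of $N^\circ$ over $\ol Y_\sigma$ is the preimage of $Y^0\subset Y^-\times_YY^+$. Hence the left arrow is $\mu(\cF_\sigma)$. The right arrow is invertible, because $\bK(0)$ is $!$-extended from $Y$ and $N^\circ$ contains the preimage of $Y$. So it remains to show that the top arrow is invertible.

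By Lemma \ref{lem-cell}(3), it suffices to prove this with $h^\circ$ replaced by the projection to $X^-/(T_\sigma\times P^-)$. We can check it after pulling back to $X^-$, where the projection becomes $A_\sigma\times X^-\to X^-$.

Let $\bK_A$ be the cube attached by Lemma \ref{lem-cube} to the $*$-extension of $k_{T_\sigma}$ to $A_\sigma$. The restriction of $\bK$ to $A_\sigma\times X^-$ is the pullback of $\bK_A$. Indeed, the corresponding statement for the $*$-extensions follows from the smoothness of $\wt X\to\ol G$ and Fact \ref{fact-toroidal}(2). We are reduced to showing that
\begin{equation}\label{eqn-line}
\Gamma_c(A_\sigma,\bK_A(\sigma))\to\Gamma_c(A_\sigma,\bK_A(0))
\end{equation}
is invertible.

Suppose that $A_\sigma=\BA^1$, and let $u:\Gm\to\BA^1$ be the inclusion. The cofiber of (\ref{eqn-line}) is $\Gamma_c(\BA^1,u_*k)$. It vanishes because, up to a shift, it is dual to $\Gamma(\BA^1,u_!k)=0$. For $A_\sigma=\BA^r$, take the $r$-th exterior tensor power of the diagram for $\BA^1$. Its vertices are $!$-extended from the strata, and its total cofiber is $(u_*k)^{\boxtimes r}$. By Lemma \ref{lem-cube}, it is $\bK_A$. So (\ref{eqn-line}) is a tensor product of isomorphisms.

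\qed[Proposition \ref{prop-split}]

\section{Step 4}\label{sec-4}

This section proves Propositions \ref{prop-relative} and \ref{prop-alpha}, and then Corollary \ref{cor-proper}. We use the following properties of $\pi:Y\to M$. It is surjective and universally closed, and $\pi_*$ preserves coherence (\cite[Theorem 4.16]{Al}). The space $M$ is of finite type, and it has an \'etale cover by affine schemes $M_i$ such that $Y\times_MM_i\simeq X_i/G_i$, with $X_i$ affine and $G_i$ reductive (\cite[Theorems A.1 and 4.12]{AHR}).

\subsection{Proof of Proposition \ref{prop-relative}}

By the projection formula, $\PsId_{Y/M}\simeq\pr_{1,\bt}(\cK\otimes^!\pr_2^!(-))$, where the projections are now those of $Y\times_MY$. The formation of $\cK$ and each of these three operations commute with \'etale base change on $M$. Hence $\PsId_{Y/M}$ extends to an endomorphism of the \'etale sheaf of categories $M'\mapsto\D(Y')$, where $Y'=Y\times_MM'$. Its value at $M'$ is $\PsId_{Y'/M'}$. When $M'$ is separated, this is $\PsId_{Y'}$.

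Choose a finite cover $\{M_i\}$ as above and embed all the $G_i$ in one group $G=\on{GL}_n$. Put $M'=\bigsqcup M_i$ and $X'=\bigsqcup G\times^{G_i}X_i$. Then $X'$ is smooth and affine, and $Y'=X'/G$.

Each term $M''$ of the \v Cech nerve of $M'\to M$ is a separated scheme of finite type, \'etale over $M'$. The corresponding stack is $(X'\times_{M'}M'')/G$, and $X'\times_{M'}M''$ is smooth and is affine over $M''$. Its connected components are thus admissible. By Theorem \ref{thm-DL}, our endomorphism is an equivalence on every term of the nerve. By descent it is an equivalence on $\D(Y)$.

\qed[Proposition \ref{prop-relative}]

\subsection{Proof of Proposition \ref{prop-alpha}}

\subsubsection{The first claim}
Let $m\in M(k)$, let $Y_m\subset Y$ be the closed fiber over $m$, and let $\iota:Y_m\times Y_m\to Y\times_MY$ be the inclusion. Both $\iota$ and $f\circ\iota$ are closed embeddings. So we have morphisms of kernels
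\[ f_*\iota_*\iota^!(\cK)\simeq f_!\iota_*\iota^!(\cK)\to f_!(\cK)\to f_*(\cK), \]
whose composition is $f_*$ of the counit. Let $\cF\in\D(Y)$ be supported on $Y_m$. Its pullback to $Y\times_MY$ is supported on $Y_m\times Y_m$, so this composition induces an isomorphism on $\cF$. Therefore $\alpha(\cF)$ is a split epimorphism.

Assume that $Y$ is miraculous and that $\cF$ is moreover indecomposable. Then $\PsId_Y(\cF)$ is indecomposable, and $\PsId_{Y/M}(\cF)\ne0$ by Proposition \ref{prop-relative}. Hence $\alpha(\cF)$ is invertible.

For $y:\on{Spec}k\to Y$, the object $y_*(k)$ is bounded holonomic and supported on $Y_{\pi(y)}$. It is a finite direct sum of indecomposable objects, so $\alpha(y_*(k))$ is invertible. But $\alpha(y_*(k))$ is the $!$-restriction of $f_!(\cK)\to f_*(\cK)$ to $Y\times\{y\}$. The cofiber of this morphism of kernels is thus a holonomic complex with zero $!$-fibers at all $k$-points. So it is zero.

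\subsubsection{The second claim}
We begin with an observation. Let $g:V\to W$ be schematic, and let $z$ be a $k$-point in the closure of its image. Then the $*$-fiber of $g_*(k_V)$ at $z$ is nonzero. Indeed, choose a smooth pointed curve $\gamma:(C,c)\to(W,z)$ whose restriction along $u:C-\{c\}\to C$ lifts to $V$. The unit $k_C\to u_*(k)$ factors through $\gamma^*g_*(k_V)$, and it is nonzero on the $*$-fiber at $c$.

Now assume that $f_!(\cK)\to f_*(\cK)$ is invertible. The diagonal of $M$ is schematic, separated and quasi-finite. So any $k$-point of $M\times M$ has an affine \'etale neighborhood $(S,s)$ with
\[ M\times_{M\times M}S=R_1\sqcup R_2, \]
where $R_1$ is finite over $S$ and $R_2$ has no point over $s$. Consider
\[ g:V:=Y\times_MR_2\to W:=(Y\times Y)\times_{M\times M}S. \]
On $W$, our isomorphism splits into two summands. The summand for $R_2$ identifies $g_!(k_V)$ with a $*$-pushforward along a map that misses the fiber $W_s$. Hence the $!$-fibers of $g_!(k_V)$ vanish on $W_s$. Since $V$ is smooth, duality shows that the $*$-fibers of $g_*(k_V)$ vanish on $W_s$.

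By the observation, the closure of $g(V)$ misses $W_s$. The map $W\to S$ is closed and $V\to R_2$ is surjective. So after shrinking $S$ around $s$, we have $R_2=\emptyset$. Thus the diagonal of $M$ is a finite monomorphism, that is, a closed embedding.

\qed[Proposition \ref{prop-alpha}]

\subsection{Proof of Corollary \ref{cor-proper}}

The category $\D(Y)$ is compactly generated by the D-modules induced from coherent sheaves, and induction intertwines the pushforward of ind-coherent sheaves with $\pi_\bt$ (\cite[\S\S8.1, 9.3]{DG13}). Hence $\pi_\bt$ preserves compact objects.

We use the main theorem of \cite{Ga16} for quasi-compact stacks: if $F:\D(Y_1)\to\D(Y_2)$ preserves compact objects and has a coherent kernel, then $\PsId_{Y_1}\circ F^R$ is given by the Verdier dual kernel. Here $F^R$ is the right adjoint.

The kernel of $\pi_\bt$ is the pushforward of $\omega_Y$ along the graph $Y\to Y\times M$. The graph is a closed embedding because $M$ is separated. Therefore
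\[ \PsId_Y\circ(\pi_\bt)^R\simeq\pi^![-2\dim Y]. \]
By Theorem \ref{thm-main}, the left-hand side has the left adjoint $\pi_\bt\circ\PsId_Y^{-1}$.

\qed[Corollary \ref{cor-proper}]

\appendix
\section{Bundles with non-reductive structure group}\label{app}
\setcounter{subsection}{1}
\setcounter{subsubsection}{0}

In this appendix, stacks are only locally of finite type. Let $C$ be any connected smooth projective curve.

\begin{thm}\label{thm-counter}
Let $P=\on{GL}_2\ltimes\Sym^2(k^2)$ be the Siegel parabolic of $\on{Sp}_4$. None of the categories $\D(\Bun_P)$, $\D(\ol\Bun_P)$, $\D(\wt\Bun_P)$ is compactly generated.
\end{thm}

We need a variant of an example in \cite{DG15}, where singular supports are used in the same way for smooth schemes containing a non-quasi-compact divisor.

\begin{lem}\label{lem-DM}
Let $W$ be a connected smooth Deligne--Mumford stack with affine diagonal. If $W$ is not quasi-compact, then $\D(W)$ is not compactly generated.
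\end{lem}

\proof
A compact object $\cF$ is coherent and is $!$-extended from a quasi-compact open substack (\cite[\S2.3]{DG15}). Choose a connected affine \'etale chart $S\to W$ with a point $s$ mapping outside that substack. Then $\on{RHom}(\cF|_S,\delta_s)=0$.

The ring $A$ of differential operators on $S$ is a simple noetherian domain, and $\cF|_S$ is a perfect complex of $A$-modules. Let $Q$ be the skew field of fractions of $A$. Suppose that $Q\otimes_A\cF|_S\ne0$. After a shift, there are a class in $H^0(\cF|_S)$ and a morphism $\cF|_S\to Q$ that is nonzero on it. Clearing denominators gives morphisms $A\to\cF|_S\to A$ with composition $a\ne0$. Applying $\Hom(-,\delta_s)$, we see that $a$ annihilates $\delta_s$. This contradicts the simplicity of $A$.

Hence the singular support of $\cF$ is a proper closed subset of the irreducible stack $T^*W$. Now fix one chart $S$. The continuous functor $Q\otimes_A(-)|_S$ kills every compact object, but it does not kill the sheaf of differential operators.

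\qed[Lemma \ref{lem-DM}]

\subsubsection{Proof of Theorem \ref{thm-counter}}
Compact generation passes to open substacks, because restriction has a continuous fully faithful right adjoint. So it suffices to treat $\Bun_P$.

Let $\mathcal Q$ classify rank $2$ bundles $E$ with a map $b:\Sym^2E\to\Omega_C$. Smooth-locally on $\Bun_{\on{GL}_2}$, represent $\on{R}\Gamma(C,\Sym^2E)$ by vector bundles $V^0\to V^1$. Then $\Bun_P=V^1/V^0$, and $\mathcal Q=\ker(V^{1,\vee}\to V^{0,\vee})$ by Serre duality. The exponential of the Serre pairing defines a Fourier transform $\D(\mathcal Q)\to\D(\Bun_P)$ relative to $\Bun_{\on{GL}_2}$. It is an equivalence in these charts, and hence globally. By Lemma \ref{lem-DM}, it suffices to find a connected smooth Deligne--Mumford open substack of $\mathcal Q$ that is not quasi-compact.

Put $\mathcal N=\Omega_C\otimes\det(E)^{-1}$. The formula $b(u,v)=u\wedge\varphi(v)$ identifies $b$ with a traceless map $\varphi:E\to E\otimes\mathcal N$. Let $W\subset\mathcal Q$ be the open substack where $\deg\mathcal N>0$, the map $\varphi$ vanishes nowhere, and $\det\varphi$ is not identically zero. On $W$, the deformation complex
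\[ \mathcal End(E)\to\mathcal Hom(\Sym^2E,\Omega_C) \]
has torsion cokernel, and its kernel is the line subbundle $\mathcal N^{-1}$ spanned by $\varphi$. So its hypercohomology vanishes in degrees $0$ and $2$. Thus $W$ is smooth and Deligne--Mumford.

It remains to find an unbounded connected component. We use spectral curves (\cite{BNR}) and the classical non-separatedness of the Picard functor of a degenerating curve. Choose $\mathcal N$ of large degree $n$, a section $a$ of $\mathcal N$ with simple zeros, and a section $c$ of $\mathcal N^2$ that is nonzero at these zeros. Let $\mathcal C\to C\times\BA^1$ be the double cover $y^2=a^2+tc$. The surface $\mathcal C$ is smooth along $t=0$. There it contains the curve $C'=\{t=0,\ y=a\}$, of self-intersection $-n$.

Let $E_m$ be the pushforward of $\mathcal O(mC')$, tensored with a square root of $\Omega_C$. Let $\varphi$ be multiplication by $y$. The pairs $(E_m,\varphi)$ agree away from the principal divisor $t=0$, so $\det E_m\simeq\det E_0=\Omega_C\otimes\mathcal N^{-1}$. We obtain maps $\BA^1\to W$. Their values at $t=1$ agree up to a scaling of $b$, and are therefore isomorphic. Hence all these maps land in one connected component.

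On the other hand, $E_m|_{t=0}$ has a quotient line bundle of degree $g(C)-1-mn$. These bundles form an unbounded family as $m\to\infty$. So the component is not quasi-compact.

\qed[Theorem \ref{thm-counter}]

\begin{thebibliography}{DG15}

\bibitem[Al]{Al} J.~Alper, \emph{Good moduli spaces for Artin stacks}, Ann. Inst. Fourier 63 (2013).

\bibitem[AHH]{AHH} J.~Alper, D.~Halpern-Leistner and J.~Heinloth, \emph{Existence of moduli spaces for algebraic stacks}, Invent. Math. 234 (2023).

\bibitem[AHR]{AHR} J.~Alper, J.~Hall and D.~Rydh, \emph{A Luna \'etale slice theorem for algebraic stacks}, Ann. of Math. 191 (2020).

\bibitem[BNR]{BNR} A.~Beauville, M.~S.~Narasimhan and S.~Ramanan, \emph{Spectral curves and the generalised theta divisor}, J. Reine Angew. Math. 398 (1989).

\bibitem[Br]{Br} T.~Braden, \emph{Hyperbolic localization of intersection cohomology}, Transform. Groups 8 (2003).

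\bibitem[BK]{BK} M.~Brion and S.~Kumar, \emph{Frobenius splitting methods in geometry and representation theory}, Progr. Math. 231, Birkh\"auser, 2005.

\bibitem[BH]{BH} C.~Bu and L.~Hennecart, \emph{Mackey formulas for smooth stacks}, arXiv:2610.29970.

\bibitem[Ch]{Ch} L.~Chen, \emph{Deligne--Lusztig duality on the moduli stack of bundles}, Represent. Theory 27 (2023), 608--668; arXiv:2008.09348.

\bibitem[DG13]{DG13} V.~Drinfeld and D.~Gaitsgory, \emph{On some finiteness questions for algebraic stacks}, Geom. Funct. Anal. 23 (2013), 149--294.

\bibitem[DG14]{DG14} V.~Drinfeld and D.~Gaitsgory, \emph{On a theorem of Braden}, Transform. Groups 19 (2014).

\bibitem[DG15]{DG15} V.~Drinfeld and D.~Gaitsgory, \emph{Compact generation of the category of D-modules on the stack of $G$-bundles on a curve}, Camb. J. Math. 3 (2015); arXiv:1112.2402.

\bibitem[Ga16]{Ga16} D.~Gaitsgory, \emph{Functors given by kernels, adjunctions and duality}, J. Algebraic Geom. 25 (2016); arXiv:1303.2763.

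\bibitem[Ga17]{Ga17} D.~Gaitsgory, \emph{A ``strange'' functional equation for Eisenstein series and miraculous duality on the moduli stack of bundles}, Ann. Sci. \'Ec. Norm. Sup\'er. 50 (2017); arXiv:1404.6780.

\bibitem[GY]{GY} D.~Gaitsgory and A.~Yom Din, \emph{An analog of the Deligne--Lusztig duality for $(\mathfrak g,K)$-modules}, Adv. Math. 333 (2018); arXiv:1708.04210.

\bibitem[Ko]{Ko} C.~Koppensteiner, \emph{Hochschild cohomology of torus equivariant D-modules}, Int. Math. Res. Not.

\bibitem[Lu]{Lu} D.~Luna, \emph{Slices \'etales}, M\'em. Soc. Math. France 33 (1973).

\bibitem[YD]{YD} A.~Yom Din, \emph{On the Deligne--Lusztig involution for character sheaves}, Selecta Math. 25 (2019).

\end{thebibliography}
\end{document}
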